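\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{subsection}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{proofs}[theorem]{Proof}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\spa}{span}

\title{Counting Components of the Variety of Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
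We study the variety of all Lie brackets on $\C^n$. The problem of estimating the number of its irreducible components goes back to Kirillov-Neretin, and the classical bounds are $e^{n/4}$ from below and $2^{n^4/6}$ from above. We prove that this number is $2^{\Theta(n^{5/2})}$. The same holds for the number of rigid Lie algebras of dimension $n$, and already for the solvable ones with vanishing second adjoint cohomology. The upper bound comes from a weighted B\'ezout inequality. The lower bound comes from storing solutions of Schubert problems in an abelian ideal.
\end{abstract}

\maketitle

\section{Introduction}

Lie algebras can be listed up to isomorphism only in small dimensions. In general one settles for a coarser question. The structure constants of $n$-dimensional Lie algebras form an affine variety, and each of its finitely many irreducible components is a maximal family of Lie algebras. How many such families are there?

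\begin{definition}
Let $\cL_n\subset\Hom(\bigwedge^2\C^n,\C^n)$ be the variety of brackets satisfying the Jacobi identity. A Lie algebra is rigid if its $GL_n$-orbit is open in $\cL_n$. Let $r(n)$ be the number of irreducible components of $\cL_n$, and $s(n)$ the number of rigid Lie algebras of dimension $n$ up to isomorphism.
\end{definition}

The closure of an open orbit is a component, so $s(n)\le r(n)$. Kirillov-Neretin \cite{kn} took up the problem of estimating the number and the dimensions of the components. For $n\le7$ the values of $r(n)$ are $1,1,2,4,7,17,49$, by Carles-Diakit\'e \cite{cd}. Neretin \cite{ne} showed that $\dim\cL_n=\frac{2}{27}n^3+O(n^{8/3})$, and Carles \cite{ca} developed the structure theory of rigid Lie algebras. Much less has been known about the number of components. The best published estimates that we know of are
\[e^{n/4}<s(n)\le r(n)<2^{n^4/6}\]
for large $n$ (see the survey \cite{bu}). B\'ezout's inequality lowers the right side to $2^{n^3/2}$, which still leaves $\log r(n)$ anywhere between the orders $n$ and $n^3$. We determine its order.

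\begin{theorem}\label{main}
There are constants $c,C>0$ such that, for all sufficiently large $n$,
\[2^{cn^{5/2}}\le s(n)\le r(n)\le 2^{Cn^{5/2}}.\]
The lower bound holds even if we count only solvable Lie algebras $\fg$ with $H^2(\fg,\fg)=0$.
\end{theorem}

We do not optimize the constants, and we do not know whether $n^{-5/2}\log r(n)$ converges.

Our proof loosely resembles Su's treatment \cite{su} of the electrical Lie algebras of Lam-Pylyavskyy \cite{lp}. There a Lie algebra is controlled from above by the action of a few generators on a spanning set of brackets. It is then identified by viewing an abelian ideal as a representation of the quotient and using the vanishing of a second cohomology group. Our bounds concern all of $\cL_n$ at once, and no theorem on electrical Lie algebras is needed.

For the upper bound, we show that every Lie algebra of dimension $n$ has a subspace $S$ of dimension $O(\sqrt n)$ with a complement $A$ such that $[A,A]\subset[S,S]$. The adjoint action of $S$ has $O(n^{5/2})$ matrix entries, and these account for essentially all of the nonlinearity in the Jacobi identity. The use of a small subspace that produces many brackets goes back to Sims' enumeration of $p$-groups \cite{si}. The exponent $5/2$ occurs there as well, in the error term of Newman-Seeley (see \cite{bnv}).

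For the lower bound, we turn a solution of $O(\ell)$ equations in $O(\ell)$ matrices of size $d$ into a Lie algebra of dimension $O(\ell^2+d)$. The solution is the action of the quotient on an abelian ideal. The transversality theorem of Mukhin-Tarasov-Varchenko \cite{mtv} supplies systems with $2^{c\ell d^2}$ rigid solutions, and we take $\ell$ of order $\sqrt n$ and $d$ of order $n$.

The paper is arranged as follows. Section \ref{components} proves Theorem \ref{main}, assuming several technical lemmas from Subsections \ref{upper}, \ref{encode} and \ref{lower}. Those lemmas are proved in Section \ref{facts}.

\section{Components of the Variety of Lie Algebras}\label{components}

\subsection{Preliminary Lemmas and Propositions}

We work over $\C$, and $\C[\eps]$ is the ring of dual numbers. All implied constants are absolute. Auxiliary notation is local to a subsection and to the proofs belonging to it.

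\begin{proposition}[\cite{nr}]\label{nr}
If $H^2(\fg,\fg)=0$, then $\fg$ is rigid.
\end{proposition}

Next consider an affine space with $m$ coordinates called \emph{parameters}, and $M$ further coordinates having \emph{weights} $w_1,\ldots,w_M\in(0,1]$. Parameters have weight $0$, and the weight of a monomial is the sum of the weights of its factors. Call a polynomial \emph{admissible} if each of its monomials has weight at most $1$ and has degree at most $9$ in the parameters.

\begin{lemma}\label{bezout}
The common zero set of any family of admissible polynomials has at most
\[9^m\binom{m+M}{m}\prod_{i=1}^M w_i^{-1}\]
irreducible components.
\end{lemma}

\begin{proof}
The admissible monomials include $1$ and all coordinates. So they embed the affine space as an open subset of a projective toric variety. Its degree is $(m+M)!$ times the volume of the convex hull of the exponents \cite[Chapter 6, Theorem 2.3]{gkz}. This hull lies in a product of two simplices, of volumes $9^m/m!$ and $(M!\prod w_i)^{-1}$. Our zero set is open in a linear section of the toric variety. By the refined B\'ezout theorem \cite[Example 12.3.1]{fu}, the number of components of a linear section is at most the degree.
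\end{proof}

Finally, let $V$ be the space of polynomials in $x$ of degree less than $N$. For $Y\in\Gr(d,V)$ and $z\in\C$, let $o_0<\cdots<o_{d-1}$ be the orders of vanishing at $z$ of the nonzero elements of $Y$. For a partition $\lambda$ inside the $d\times(N-d)$ rectangle, the Schubert variety $\Omega_\lambda(z)$ is defined by $o_{d-i}\ge d-i+\lambda_i$ for all $i$. Let $U_\lambda$ be the irreducible $GL_d$-representation of highest weight $\lambda$.

\begin{theorem}[\cite{mtv}]\label{mtv}
Let $z_1,\ldots,z_k$ be distinct real numbers, and suppose that $\sum_j|\lambda^j|=d(N-d)$. Then the varieties $\Omega_{\lambda^j}(z_j)$ meet transversally. The number of intersection points is the multiplicity of $\det^{N-d}$ in $U_{\lambda^1}\otimes\cdots\otimes U_{\lambda^k}$.
\end{theorem}

\subsection{Upper Bound}\label{upper}

We begin with two facts about an arbitrary bilinear map $\beta:D\times D\to D$, where $\dim D=N$. For subspaces $S$ and $T$, let $\beta(S,T)$ denote the span of the values on $S\times T$.

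\begin{lemma}\label{firstorder}
Let $S\subset D$ be a subspace and $l\ge1$. There are a subspace $T\subset D$ of dimension at most $l$ and a subspace $X\subset S$ of codimension at most $N/l$ in $S$ such that $\beta(X,D)\subset\beta(S,T)$.
\end{lemma}

\begin{proof}See Proof \ref{prooffirstorder}.\end{proof}

\begin{lemma}\label{secondorder}
There is a decomposition $D=S\oplus A$ with $\dim S\le4(\sqrt N+1)$ and $\beta(A,A)\subset\beta(S,S)$.
\end{lemma}

\begin{proof}See Proof \ref{proofsecondorder}.\end{proof}

It is convenient to treat vectors and covectors together. Put $N=2n$ and $D=\C^n\oplus(\C^n)^*$, with the symmetric form $\la x+\xi,y+\eta\ra=\xi(y)+\eta(x)$. Any $\nu\in\Hom(\bigwedge^2\C^n,\C^n)$ defines a bracket
\[[x+\xi,y+\eta]=\nu(x,y)-\eta(\nu(x,\cdot))+\xi(\nu(y,\cdot))\]
on $D$. It is linear in $\nu$, and $\la[a,b],c\ra$ is alternating in $a,b,c$. If $\nu\in\cL_n$, then $D$ is the semidirect product with the coadjoint representation. Hence $\nu\in\cL_n$ if and only if
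\begin{equation}\label{jacobi}
\la[a,b],[c,d]\ra+\la[b,c],[a,d]\ra+\la[c,a],[b,d]\ra=0\qquad\text{for all }a,b,c,d\in D.
\end{equation}

We now add coordinates so that \eqref{jacobi} becomes admissible. Let $q=2^J$ be the least power of $2$ with $q\ge4(\sqrt N+1)$. Let the indices run over
\[0\le j\le J,\qquad 1\le u\le 2^{-j}q,\qquad 1\le v\le2^{j+1}q,\]
and put $\delta_j=4^{-j-1}$. The weighted coordinates are:
\begin{itemize}
\item the entries of $\nu$, of weight $1$;
\item the entries of $N\times N$ matrices $\Xi_{ju}$, of weight $\delta_j$;
\item the entries of $N\times N$ matrices $\Theta_{jv}$, of weight $1-3\delta_j$.
\end{itemize}
The parameters are the entries of vectors $x_{ju},p_{juv}\in D$, of covectors $\phi_{ju},\lambda_{juv}\in D^*$, and of a square matrix $G$ of size $2q^2$. Let $H$ be the Gram matrix of the $2q^2$ vectors $p_{0uv}$, and define operators on $D$ by
\[\pi_j=\sum_u\phi_{ju}(\cdot)\,x_{ju},\qquad \alpha=1-\sum_j\pi_j,\qquad \psi_j=\sum_{u,v}\lambda_{juv}(\cdot)\,p_{juv}.\]
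Let $W$ be the zero set of the following equations, for all indices and all $a,b\in D$:
\begin{gather}
\ad x_{ju}=\Xi_{ju},\qquad \ad p_{juv}=\Xi_{ju}\Theta_{jv}-\Theta_{jv}\Xi_{ju},\label{e1}\\
\psi_j[\pi_ja,b]=[\pi_ja,b],\qquad \psi_0[\alpha a,\alpha b]=[\alpha a,\alpha b],\label{e2}\\
HGH=H.\label{e3}
\end{gather}
All of them are admissible.

\begin{lemma}\label{onto}
Every $\nu\in\cL_n$ extends to a point of $W$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{secondorder} to the bracket of $D$, and put $S_0=S$. Given $S_j$ with $\dim S_j\le2^{-j}q$, apply Lemma \ref{firstorder} with $l=2^jq$. This gives $T_j$ and $X_j\subset S_j$ with $[X_j,D]\subset[S_j,T_j]$. Let $S_{j+1}$ be a complement of $X_j$ in $S_j$. Then $\dim S_{j+1}\le N/(2^jq)\le2^{-j-1}q$. In particular $S_{J+1}=0$, so
\[D=A\oplus X_0\oplus\cdots\oplus X_J.\]
Replace $T_0$ by $T_0+S$. Choose the $x_{ju}$ to span $S_j$, and choose vectors $t_{jv}$ spanning $T_j$. Put
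\[p_{juv}=[x_{ju},t_{jv}],\qquad\Xi_{ju}=\ad x_{ju},\qquad\Theta_{jv}=\ad t_{jv}.\]
Then \eqref{e1} holds by the Jacobi identity. Choose the $\phi_{ju}$ so that $\pi_j$ is the projection onto $X_j$ in the above decomposition, and the $\lambda_{juv}$ so that $\psi_j$ is a projection onto $[S_j,T_j]$. Since $[A,A]\subset[S,S]\subset[S_0,T_0]$, we get \eqref{e2}. Finally, \eqref{e3} has a solution $G$ for every square matrix $H$.
\end{proof}

\begin{lemma}\label{rewrite}
For fixed $a,b,c,d\in D$, the function $\la[a,b],[c,d]\ra$ agrees on $W$ with an admissible polynomial.
\end{lemma}

\begin{proof}See Proof \ref{proofrewrite}.\end{proof}

\begin{theorem}\label{uppertheorem}
The intersection of $\cL_n$ with any linear subspace has at most $2^{O(n^{5/2})}$ irreducible components. In particular $r(n)\le2^{O(n^{5/2})}$.
\end{theorem}

\begin{proof}
Let $W'\subset W$ be the set where $\nu$ lies in the given intersection. By \eqref{jacobi} and Lemma \ref{rewrite}, $W'$ is cut out by admissible polynomials. By Lemma \ref{onto} it maps onto the intersection, so it suffices to bound the number of components of $W'$.

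There are $m=O(N^2\log N)$ parameters and $M=O(N^3)$ weighted coordinates. So the logarithm of $9^m\binom{m+M}{m}$ is $O(N^2\log^2N)$. The entries of $\nu$ contribute nothing to $\sum_i\log w_i^{-1}$, which equals
\[N^2q\sum_{j=0}^{J}\left(2^{-j}(j+1)\log4+2^{j+1}\log\frac{1}{1-3\cdot4^{-j-1}}\right).\]
The $j$-th summand is $O((j+1)2^{-j})$, so the total is $O(N^2q)=O(n^{5/2})$. Now apply Lemma \ref{bezout}.
\end{proof}

\subsection{Triangular Algebras}\label{triangular}

Our rigid Lie algebras will come from associative ones. The reduction to weight zero used here is classical; compare Carles \cite{ca} and, for incidence algebras, Coll-Gerstenhaber \cite{cg}.

A \emph{triangular algebra} is a finite dimensional associative algebra $\Lambda$ with orthogonal idempotents $e_i$ summing to $1$, indexed by a totally ordered set of \emph{vertices}, such that the spaces $\Lambda_{ij}=e_i\Lambda e_j$ satisfy $\Lambda_{ii}=\C e_i$, and $\Lambda_{ij}=0$ for $i<j$. We also require the graph with an edge $ij$ whenever $\Lambda_{ij}\ne0$ to be connected. Put $\fn=\bigoplus_{i>j}\Lambda_{ij}$. A linear map is \emph{graded} if it respects this decomposition. Under the commutator,
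\[\fg(\Lambda)=\Lambda/\C1=\ft\ltimes\fn\]
is a solvable Lie algebra, where $\ft$ is spanned by the $e_i$. The nonzero $\Lambda_{ij}$ with $i>j$ are weight spaces for $\ft$, of distinct nonzero weights $\omega_i-\omega_j$. By connectedness, $\ft$ acts faithfully on $\fn$.

\begin{definition}
A triangular algebra is tight if the following hold.
\begin{enumerate}
\item[(T1)] For every graded derivation of the associative algebra $\fn$, there are scalars $c_i$ such that it acts on each $\Lambda_{ij}$ by $c_i-c_j$.
\item[(T2)] Every associative deformation over $\C[\eps]$ of the products $\Lambda_{ij}\otimes\Lambda_{jk}\to\Lambda_{ik}$, $i>j>k$, becomes constant after a graded change of basis congruent to $1$ modulo $\eps$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{tightrigid}
If $\Lambda$ is tight and $\fg=\fg(\Lambda)$, then $H^2(\fg,\fg)=0$.
\end{proposition}

\begin{proof}
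The algebra $\ft$ acts semisimply on cochains and trivially on cohomology. So it suffices to consider a cocycle $\varphi$ of weight zero. By Cartan's formula, $\varphi(h,\cdot)$ is a derivation of $\fg$ of weight zero for each $h\in\ft$.

Let $\theta$ be any derivation of weight zero. Applying it to $[h,x]=(\omega_i-\omega_j)(h)x$, for $x\in\Lambda_{ij}$, gives $[\theta h,x]=0$. Hence $\theta(\ft)=0$. For $x\in\Lambda_{ij}$ and $y\in\Lambda_{jk}$ with $i>j>k$ we have $[x,y]=xy$, so $\theta$ is an associative derivation of $\fn$. By (T1), $\theta\in\ad\ft$.

Thus $\varphi(h,\cdot)=\ad a(h)$ for a linear map $a:\ft\to\ft$. Extend $a$ by zero on $\fn$, and subtract the coboundary $[ax,y]+[x,ay]-a[x,y]$. We may now assume that $\varphi(\ft,\fg)=0$.

For $i>j$ and $k>l$, the sum $\omega_i-\omega_j+\omega_k-\omega_l$ can be a weight of $\fg$ only if $j=k$ or $l=i$, and these cannot both hold. So $\varphi$ amounts to a deformation of the products in (T2). The Jacobi identity for $x\in\Lambda_{ij}$, $y\in\Lambda_{jk}$, $z\in\Lambda_{kl}$ says that the deformed products satisfy $(xy)z=x(yz)$. By (T2), $\varphi$ is the coboundary of a graded map extended by zero on $\ft$.
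\end{proof}

\begin{lemma}\label{distinct}
Consider $K$ triangular algebras with the same vertices and the same dimensions $\dim\Lambda_{ij}$. Suppose that no two of the algebras $\fn$ are related by a graded isomorphism. Then the Lie algebras $\fg(\Lambda)$ fall into at least $K/n!$ isomorphism classes, where $n=\dim\fg(\Lambda)$.
\end{lemma}

\begin{proof}
In a given class, choose isomorphisms from one member to all the members. Since $\ft$ is a Cartan subalgebra and Cartan subalgebras are conjugate, we may assume that they preserve $\ft$. Each then permutes the common set of nonzero weights, which has at most $n$ elements. If two of them induce the same permutation, their quotient restricts to a graded isomorphism of the associative algebras $\fn$. So the class has at most $n!$ members.
\end{proof}

\subsection{Matrix Equations}\label{encode}

A \emph{system of size $t$} consists of a set $G$ of at most $t$ letters and at most $t$ equations, each of the form $ab=c$ or $a+b=c$ with $a,b,c\in G$. A solution $\rho$ in $d\times d$ matrices is \emph{exceptional} if only scalars commute with all the $\rho(a)$, and every solution over $\C[\eps]$ reducing to $\rho$ is conjugate to $\rho$ by a matrix congruent to $1$ modulo $\eps$.

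We will attach a triangular algebra to each solution. The letters will not have vertices of their own, since that would cost $d$ dimensions per letter. They will be basis vectors of two spaces $X$ and $Z$, and many small modules will hold these bases and the equations in place. This use of projective frames is familiar from the universality theorem of Mn\"ev \cite{mn}.

Introduce symbols $x_a,z_a$ for $a\in G\sqcup\{1\}$. Let $u_r=v_r$, $r\in E$, be the following list of formal equations:
\begin{alignat*}{2}
z_ax_1&=z_1x_a&\qquad&\text{for each }a\in G,\\
z_ax_b&=z_1x_c&&\text{for each equation }ab=c,\\
z_1x_a+z_bx_1&=z_1x_c&&\text{for each equation }a+b=c.
\end{alignat*}
Let $X$ have the basis $x_*,x_a,y_r,y'_r$, and let $Z$ have the basis $z_*,z_a,w_r$, where $a\in G\sqcup\{1\}$ and $r\in E$. Write $zx$ for $z\otimes x$. Let $R\subset Z\otimes X$ be spanned by the vectors
\begin{equation}\label{relations}
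\begin{gathered}
z_*y_r,\qquad z_*y'_r,\qquad w_rx_*,\qquad z_*(x_1-x_*),\qquad(z_1-z_*)x_*,\\
u_r-v_r-w_r(y_r-y'_r).
\end{gathered}
\end{equation}
For a set $I$ of basis vectors of $X$ or of $Z$, let $\chi_I$ be the functional equal to $1$ on $I$ and to $0$ on the other basis vectors. The vectors $y_r,y'_r,w_r$ were added for the sake of the next lemma.

\begin{lemma}\label{rankone}
There is a set $\cP$ of $O(t^2)$ pairs $(J,I)$, involving only $O(t)$ different nonempty sets $J$ and $I$, such that $R$ is the common kernel of the functionals $\chi_J\otimes\chi_I$.
\end{lemma}

\begin{proof}See Proof \ref{proofrankone}.\end{proof}

Let $B$ be the triangular algebra on the vertices $3>2>1$ with
\[B_{21}=X,\qquad B_{32}=Z,\qquad B_{31}=(Z\otimes X)/R.\]
A $B$-module is a triple $N=(N_1,N_2,N_3)$ with maps $X\otimes N_1\to N_2$ and $Z\otimes N_2\to N_3$ whose composite kills $R\otimes N_1$. A subspace $L\subset X^*$ gives a module $N(L)=(\C,L^*,0)$ through the surjection $X\to L^*$. Likewise $L\subset Z^*$ gives $N(L)=(0,\C,L^*)$. An inclusion $L'\subset L$ gives a surjection $N(L)\to N(L')$.

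Call a set of basis vectors of $X$ or of $Z$ a \emph{frame set} if it is a singleton or the whole basis. Call it \emph{marked} if it is a frame set or occurs in $\cP$. Given a solution $\rho$, form a quiver $\Gamma$, with a $B$-module $N^a$ at each vertex $a$ and a homomorphism along each arrow, as follows.

\begin{enumerate}
\item For each marked set $I$ there is a vertex, the \emph{point} $I$, with the module $N(\C\chi_I)$.

\item For each marked set $I$ that is not a frame set there are two vertices, with the modules $N(L_I)$ and $N(L'_I)$, where
\[L_I=\spa\{\chi_{\{i\}}:i\in I\},\qquad L'_I=\spa\bigl(\{\chi_{\rm all}\}\cup\{\chi_{\{i\}}:i\notin I\}\bigr).\]
Here $\chi_{\rm all}$ belongs to the whole basis. Note that $L_I\cap L'_I=\C\chi_I$. Each of the two vertices has arrows to the point $I$ and to the points in its displayed basis, carrying the natural surjections.

\item For each $(J,I)\in\cP$ there are two new vertices, placed between the points $J$ and $I$ as in
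\[N(\C\chi_J)\longleftarrow N(\C\chi_J)\longrightarrow(\C,\C,\C)\longrightarrow N(\C\chi_I).\]
On $(\C,\C,\C)$ the space $X$ acts by $\chi_I$ and $Z$ acts by $\chi_J$. The three maps are the identity, the inclusion and the projection.

\item There is an isolated vertex with the module $M(\rho)=(\C^d,\C^d,\C^d)$. Here $x_*,x_1,z_*,z_1$ act by $1$, the vectors $y_r,y'_r,w_r$ act by $0$, and $x_a,z_a$ act by $\rho(a)$ for $a\in G$.

\item To adjust the dimension, we allow any number of further connected components $S$ or $S\xrightarrow{1}S$, where $S=(0,0,\C)$.
\end{enumerate}

The quiver is acyclic. There is at most one directed path between any two vertices, and every path carries a nonzero map. Define $\Lambda(\rho)$ on the vertices $3,2,1$ together with those of $\Gamma$ by
\[\Lambda_{ij}=B_{ij},\qquad\Lambda_{ia}=N^a_i,\qquad\Lambda_{ab}=\spa\{\text{paths from $a$ to $b$}\},\qquad \Lambda_{ai}=0,\]
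for $i,j\in\{1,2,3\}$ and $a,b\in\Gamma$. The algebra $B$ acts on the modules from the left, paths act on them from the right, and paths multiply by concatenation. This is a triangular algebra for any order in which $3,2,1$ come first and arrows decrease. Note that $M(\rho)$ is an abelian ideal of $\fg(\Lambda(\rho))$, and that the quotient by it does not depend on $\rho$.

\begin{lemma}\label{tight}
If $\rho$ is exceptional, then $\Lambda(\rho)$ is tight. If the algebras $\fn$ of $\Lambda(\rho)$ and $\Lambda(\rho')$ are related by a graded isomorphism, then $\rho$ and $\rho'$ are conjugate.
\end{lemma}

\begin{proof}See Proof \ref{prooftight}.\end{proof}

\begin{theorem}\label{transfer}
There is an absolute constant $C_0$ with the following property. Suppose that a system of size $t$ has $K$ pairwise nonconjugate exceptional solutions in $d\times d$ matrices. Then for every $n\ge C_0t^2+3d$ there are at least $K/n!$ pairwise nonisomorphic solvable Lie algebras $\fg$ of dimension $n$ with $H^2(\fg,\fg)=0$.
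\end{theorem}

\begin{proof}
We have $\dim B=O(t^2)$. Items (1) and (2) give $O(t)$ vertices, each contributing $O(t)$ to $\dim\Lambda(\rho)$ through its module and its outgoing arrows. Item (3) contributes $O(1)$ for each of $O(t^2)$ pairs, and it contains all paths of length greater than one. Item (4) contributes $3d+1$. The components in (5) contribute $2$ and $5$, so they can add any integer that is at least $4$. Hence we can arrange $\dim\fg(\Lambda(\rho))=n$ with the same quiver for all $\rho$. Now use Lemma \ref{tight}, Proposition \ref{tightrigid} and Lemma \ref{distinct}.
\end{proof}

\subsection{Lower Bound}\label{lower}

Fix $m\ge1$, and let $V$ be the space of polynomials in $x$ of degree less than $7m$. For $0\le j\le10$, let $F_j\subset V$ consist of the multiples of $(x-j)^{2m}$. Consider
\[\Omega_j=\{Y\in\Gr(2m,V):\dim(Y\cap F_j)\ge m\},\qquad\Sigma=\Omega_1\cap\cdots\cap\Omega_{10}.\]
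Here $\Omega_j=\Omega_\lambda(j)$ for the $m\times m$ square $\lambda$, and $\dim\Gr(2m,V)=10m^2$. So Theorem \ref{mtv} applies.

\begin{lemma}\label{schubert}
The set $\Sigma$ has at least $2^{m^2}$ elements. For $Y\in\Sigma$, we have $V=Y\oplus F_0$, and the orders of vanishing of $Y$ at each of $1,\ldots,10$ are exactly $0,\ldots,m-1,\ 2m,\ldots,3m-1$.
\end{lemma}

\begin{proof}See Proof \ref{proofschubert}.\end{proof}

\begin{proposition}\label{manysolutions}
For each $\ell\ge1$ there is a system of size $O(\ell)$ which, for every $m\ge1$, has at least $2^{\ell m^2}$ pairwise nonconjugate exceptional solutions in $7m\times7m$ matrices.
\end{proposition}

\begin{proof}
Take letters $e,f,h$, $p_0,\ldots,p_{10}$ and $q_1,\ldots,q_{10}$, with the equations
\begin{gather*}
[h,e]=2e,\qquad[h,f]=-2f,\qquad[e,f]=h,\\
p_j^2=p_j,\qquad q_j^2=q_j,\qquad[p_j,h-2jf]=0,\qquad[q_j,h-2jf]=0.
\end{gather*}
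Add $\ell$ separate groups of letters $y,k_1,\ldots,k_{10}$, each subject to
\begin{equation}\label{copy}
yp_0=y,\quad p_0y=p_0,\qquad k_jq_j=k_j,\quad q_jk_j=q_j,\qquad yk_j=k_j,\quad p_jk_j=0.
\end{equation}
These equations have integer coefficients and no constant terms. Move negative terms to the other side, name every partial sum and product by a new letter, and express zero by a letter $o$ with $o+o=o$. This gives a system of size $O(\ell)$ with the same solutions over $\C$ and over $\C[\eps]$.

Let $e,f,h$ act on $V$ by the irreducible representation
\[f=\frac{d}{dx},\qquad h=2x\frac{d}{dx}-(7m-1),\qquad e=(7m-1)x-x^2\frac{d}{dx}\]
of $\mathfrak{sl}_2$. The operator $h-2jf$ has the eigenbasis $(x-j)^a$, with distinct eigenvalues. In this basis, let $p_j$ be the coordinate projection onto the range $a<2m$, and $q_j$ the one onto the range $2m\le a<3m$. Thus $\ker p_j=F_j$.

Over $\C$ or $\C[\eps]$, the equations \eqref{copy} now say that $y$ is a projection along $F_0$, that $k_j$ is a projection along $\ker q_j$, and that the image of $k_j$ lies both in the image of $y$ and in $F_j$. For $Y\in\Sigma$, Lemma \ref{schubert} shows that $Y$ is a complement of $F_0$, and that $K_j=Y\cap F_j$ has dimension $m$ and is a complement of $\ker q_j$. So the projections onto $Y$ and the $K_j$ solve \eqref{copy}. Choosing $Y$ independently in the $\ell$ groups gives $|\Sigma|^\ell$ solutions. By Schur's lemma for $\mathfrak{sl}_2$, they are pairwise nonconjugate and commute only with scalars.

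Consider a deformation of one of them over $\C[\eps]$. By Whitehead's lemma we may conjugate it so that $e,f,h$ are constant. The idempotents $p_j,q_j$ commute with a constant operator having distinct eigenvalues, so they are constant. In each group, the image of $y$ defines a tangent vector $\theta\in\Hom(Y,V/Y)$. This image contains a deformation of $K_j$ inside $F_j[\eps]$, so
\[\theta(K_j)\subset(Y+F_j)/Y\qquad(1\le j\le10).\]
As $\dim K_j=m$, this is the condition for $\theta$ to be tangent to $\Omega_j$ at its smooth point $Y$. Theorem \ref{mtv} gives $\theta=0$, so $y$ is constant. The image of $k_j$ is then a free summand of rank $m$ in $K_j[\eps]$, so $k_j$ is constant too. Hence the solutions are exceptional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound is Theorem \ref{uppertheorem}. For the lower bound take $m=\ell^2$ in Proposition \ref{manysolutions}. Then Theorem \ref{transfer} applies to all $n\ge C_1\ell^2$, for an absolute constant $C_1$. With $\ell=\lfloor\sqrt{n/C_1}\rfloor$, we obtain at least $2^{\ell^5}/n!$ solvable Lie algebras of dimension $n$ with $H^2(\fg,\fg)=0$. They are rigid by Proposition \ref{nr}, and $\log n!=o(n^{5/2})$.
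\end{proof}

\begin{corollary}
The variety of solvable brackets on $\C^n$ has $2^{\Theta(n^{5/2})}$ irreducible components. The variety of nilpotent brackets has at most $2^{O(n^{5/2})}$.
\end{corollary}

\begin{proof}
Each variety is the $GL_n$-saturation of a linear section of $\cL_n$. In the first case we require the standard complete flag to consist of ideals, and in the second case to be a central series. Since $GL_n$ is connected, Theorem \ref{uppertheorem} gives both upper bounds. The orbit closures of the rigid solvable algebras of Theorem \ref{main} give the lower bound.
\end{proof}

\section{Proofs of the Technical Lemmas}\label{facts}

\subsection{Proofs for the Upper Bound in \ref{upper}}

The first argument is the standard one for spaces of matrices of bounded rank, as in Flanders \cite{fl}. The second carries it one order further. For linear maps $s:\C^k\to D$ and $t:\C^l\to D$, put
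\[b_{s,t}=\beta\circ(s\otimes t):\C^k\otimes\C^l\to D.\]
Let $K$ be its kernel and $P$ its image. Let $K_1\subset\C^k$ be spanned by the contractions $(1\otimes\tau)\kappa$, and $K_2\subset\C^l$ by the contractions $(\sigma\otimes1)\kappa$, where $\kappa\in K$ and $\sigma,\tau$ are linear functionals. Since $K\subset K_1\otimes\C^l$ and $\dim K\ge kl-N$, the codimension of $K_1$ is at most $N/l$. Likewise the codimension of $K_2$ is at most $N/k$.

\begin{proofs}[of Lemma \ref{firstorder}]\label{prooffirstorder}
Fix $s$ with image $S$, and choose $t$ so that $b_{s,t}$ has maximal rank. For $v\in D$ and a functional $\tau$, replace $t$ by $t+\eta\,\tau(\cdot)v$. The rank is constant for small $\eta\in\C$. So the kernels form a vector bundle, and any $\kappa\in K$ extends to a holomorphic section $\kappa+\eta\kappa'+\cdots$. Taking the coefficient of $\eta$, we get
\[b_{s,t}(\kappa')+\beta\bigl(s(1\otimes\tau)\kappa,\,v\bigr)=0.\]
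Hence $\beta(sK_1,D)\subset P$. Take $X=sK_1$ and $T=t(\C^l)$.\qed
\end{proofs}

\begin{proofs}[of Lemma \ref{secondorder}]\label{proofsecondorder}
Take $k=l=\lfloor\sqrt N\rfloor+1$, and choose both $s$ and $t$ so that $b=b_{s,t}$ has maximal rank. The preceding proof, applied on each side, gives
\begin{equation}\label{bothsides}
\beta(sK_1,D)\subset P,\qquad\beta(D,tK_2)\subset P.
\end{equation}
Since $k^2>N$, we can fix $\kappa\in K$ and functionals $\sigma,\tau$ with $(\sigma\otimes\tau)\kappa=1$. For $u,v\in D$, replace $s$ by $s+\zeta\,\sigma(\cdot)u$ and $t$ by $t+\eta\,\tau(\cdot)v$. As before, $\kappa$ extends to a section $\kappa+\zeta\kappa_1+\eta\kappa_2+\zeta\eta\kappa_3+\cdots$ of the kernel bundle. The coefficients of $\zeta$, $\eta$ and $\zeta\eta$ give
\begin{gather}
b(\kappa_1)=-\beta\bigl(u,\,t(\sigma\otimes1)\kappa\bigr),\qquad b(\kappa_2)=-\beta\bigl(s(1\otimes\tau)\kappa,\,v\bigr),\label{linear}\\
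b(\kappa_3)+\beta\bigl(u,\,t(\sigma\otimes1)\kappa_2\bigr)+\beta\bigl(s(1\otimes\tau)\kappa_1,\,v\bigr)+\beta(u,v)=0.\label{mixed}
\end{gather}
By \eqref{linear}, the class of $\kappa_1$ modulo $K$ is a linear function of $u$ alone. So $u\mapsto(1\otimes\tau)\kappa_1$ is a well defined linear map $D\to\C^k/K_1$. Similarly $v\mapsto(\sigma\otimes1)\kappa_2$ is a linear map $D\to\C^k/K_2$. Let $A'$ be the intersection of the two kernels. Its codimension is at most $2N/k\le2k$, and \eqref{bothsides} and \eqref{mixed} give $\beta(A',A')\subset P$.

Let $S$ be the sum of the images of $s$ and $t$ and a complement of $A'$. Then $\dim S\le4k$ and $P\subset\beta(S,S)$. Take for $A$ a complement of $S$ contained in $A'$.\qed
\end{proofs}

\begin{proofs}[of Lemma \ref{rewrite}]\label{proofrewrite}
All identities below hold on $W$, and none uses the Jacobi identity. Put
\[y_j(a,b)=\sum_u\bigl(\phi_{ju}(a)\,\Xi_{ju}b-\phi_{ju}(b)\,\Xi_{ju}\alpha a\bigr),\qquad C_{juv}=\Xi_{ju}\Theta_{jv}-\Theta_{jv}\Xi_{ju}.\]
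These have weights $\delta_j$ and $1-2\delta_j$. By \eqref{e1} we have $y_j(a,b)=[\pi_ja,b]-[\pi_jb,\alpha a]$, so
\[[a,b]=[\alpha a,\alpha b]+\sum_jy_j(a,b).\]
Therefore
\begin{equation}\label{three}
\la[a,b],[c,d]\ra=\sum_j\la y_j(a,b),[c,d]\ra+\sum_j\la y_j(c,d),[\alpha a,\alpha b]\ra+\la[\alpha a,\alpha b],[\alpha c,\alpha d]\ra.
\end{equation}
Since $\la[\cdot,\cdot],\cdot\ra$ is alternating, \eqref{e1} also gives $\la p_{juv},[c,d]\ra=\la C_{juv}c,d\ra$. By \eqref{e2}, $y_j(a,b)$ is fixed by $\psi_j$. Hence
\[\la y_j(a,b),[c,d]\ra=\sum_{u,v}\lambda_{juv}\bigl(y_j(a,b)\bigr)\,\la C_{juv}c,d\ra.\]
The right side has weight $1-\delta_j$ and degree at most $4$ in the parameters. The terms of the second sum in \eqref{three} are rewritten in the same way, with degree at most $8$.

For the last term, write $i$ for an index $0uv$. By \eqref{e3}, any two vectors $y,y'$ in the span of the $p_i$ satisfy $\la y,y'\ra=\sum_{i,i'}G_{ii'}\la p_i,y\ra\la p_{i'},y'\ra$. By \eqref{e2} this applies to our two vectors, so
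\[\la[\alpha a,\alpha b],[\alpha c,\alpha d]\ra=\sum_{i,i'}G_{ii'}\,\la C_i\alpha a,\alpha b\ra\,\la C_{i'}\alpha c,\alpha d\ra.\]
The right side has weight $2(1-2\delta_0)=1$ and degree at most $9$ in the parameters.\qed
\end{proofs}

\subsection{Proofs for Matrix Equations in \ref{encode}}

\begin{proofs}[of Lemma \ref{rankone}]\label{proofrankone}
Each $u_r$ and each $v_r$ is a sum of distinct monomials, none of which is $z_1x_1$. Let $\cP$ consist of the following pairs.
\begin{enumerate}
\item[(i)] $(\{z\},\{x\})$, for each monomial $zx$ that does not occur in \eqref{relations} before cancellation.
\item[(ii)] $(\{w_r\},\{y_r,y'_r\})$, for each $r\in E$.
\item[(iii)] For each monomial $z_ax_b$ occurring in some $u_r$ or $v_r$, the pair with
\begin{align*}
J&=\{z_a\}\cup\{w_r:r\in E\},\\
I&=\{x_b\}\cup\{y_r:z_ax_b\text{ occurs in }u_r\}\cup\{y'_r:z_ax_b\text{ occurs in }v_r\}.
\end{align*}
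\item[(iv)] $(\{z_*,z_1\},\{x_*,x_1\})$.
\end{enumerate}
There are $O(t)$ singletons and $O(t)$ pairs of types (ii)--(iv). Each of the functionals kills all the vectors in \eqref{relations}. For type (iii) this holds because $z_*\notin J$ and $x_*\notin I$, while $u_r$ has the same value as $w_ry_r$, and $v_r$ the same value as $w_ry'_r$. For type (iv) it holds because $z_1x_1$ does not occur. The other two types are immediate.

Conversely, take a tensor killed by all the functionals. Subtracting an element of $R$, we may assume that its coefficients at $z_*y_r$, $z_*y'_r$, $w_rx_*$, $z_*x_1$, $z_1x_*$ and $w_ry_r$ vanish. By (i), it can then involve only the $w_ry'_r$, the monomials $z_ax_b$ in (iii), and $z_*x_*$. These coefficients vanish, in this order, by (ii), (iii) and (iv).\qed
\end{proofs}

\begin{proofs}[of Lemma \ref{tight}]\label{prooftight}
Each module $N^a$ other than $M(\rho)$ is generated by a one dimensional component $N^a_i$. For an arrow $a\to b$, the corresponding component $N^b_i$ is also one dimensional. So these modules have only scalar endomorphisms, and $\Hom_B(N^a,N^b)$ is one dimensional for each arrow. Since $x_*$ and $z_*$ act by $1$, homomorphisms $M(\rho)\to M(\rho')$ are the same as intertwiners from $\rho$ to $\rho'$.

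\emph{Graded isomorphisms.} The modules at the points of frame sets show that a graded isomorphism preserves each coordinate functional on $X$, and their sum, up to a scalar. So it is a scalar on $X$, and likewise on $Z$. After rescaling its second and third components on $M(\rho)$, we get an isomorphism $M(\rho)\cong M(\rho')$. This proves the last assertion.

\emph{Condition} (T1). Let $\theta$ be a graded derivation. The same argument, applied to $1+\eps\theta$, shows that $\theta$ is a scalar on $X$ and on $Z$. Subtracting a derivation of the form $c_i-c_j$, we make it zero on $X$ and $Z$, and hence on $B_{31}$. Now $\theta$ is an endomorphism of each $N^a$, so it is a scalar there. By a choice of the $c_a$ we make all these scalars zero. Each nonzero $\Lambda_{ab}$ is spanned by one path, which acts by a nonzero map. So $\theta$ vanishes on it as well.

\emph{Condition} (T2). In a deformation, the product $(Z\otimes X)[\eps]\to B_{31}[\eps]$ is still surjective. Its kernel $R_\eps$ is a free summand of rank $\dim R$. By associativity, each $N^a$ deforms to a module on which $R_\eps$ acts by zero, and the arrows act by homomorphisms. All changes of basis below are congruent to $1$ modulo $\eps$.

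Each point $I$ gives a deformation of $\chi_I$. The deformed coordinate functionals form a basis, and in this basis the deformed $\chi_{\rm all}$ has coefficients congruent to $1$. So after changes of basis in $X$ and $Z$, the functionals of all frame sets are constant up to units.

A deformation of $N(L)$ gives a free summand of $X^*[\eps]$ or $Z^*[\eps]$ of rank $\dim L$, and this summand determines it up to a change of basis. An arrow to a point forces the summand to contain the functional of that point. So in item (2) the summands contain the displayed bases, and they equal $L_I[\eps]$ and $L'_I[\eps]$. The deformed $\chi_I$ lies in both. Hence every marked functional is constant up to a unit.

The arrows in item (3) now show that $X$ and $Z$ act on the two new modules there by unit multiples of the original functionals. In particular $\chi_J\otimes\chi_I$ kills $R_\eps$ for each $(J,I)\in\cP$. By Lemma \ref{rankone} we have $R_\eps\subset R[\eps]$, with equality by rank. A change of basis in $B_{31}$ makes the product of $B$ constant. Changes of basis in the modules then make every module other than $M(\rho)$ constant. Since the relevant Hom spaces are one dimensional, each arrow acts by a unit multiple of its original map. Rescale the arrows to remove these units, and rescale each path of length two so that it is the product of its arrows.

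It remains to treat $M(\rho)$. Change bases in its second and third components so that $x_*$ and $z_*$ act by $1$. By the first row of \eqref{relations}, the vectors $y_r,y'_r,w_r$ act by $0$, and $x_1,z_1$ act by $1$. The second row then says that $z_a$ and $x_a$ act by the same matrix, and that these matrices solve the system. Since $\rho$ is exceptional, one change of basis, applied to all three components, makes them constant. The actions of $B_{31}$ and of the paths of length two are determined by associativity, so all products are now constant.\qed
\end{proofs}

\subsection{Proofs for the Lower Bound in \ref{lower}}

\begin{proofs}[of Lemma \ref{schubert}]\label{proofschubert}
The Wronskian of $Y\in\Gr(2m,V)$ is a nonzero polynomial of degree at most $10m^2$. Its order at a point is $\sum_i(o_i-i)$. If $Y\in\Omega_j$, then $o_i\ge i+m$ at the point $j$ for all $i\ge m$, so the order there is at least $m^2$. For $Y\in\Sigma$, equality must therefore hold at each of $1,\ldots,10$, and there is no other zero. This gives the stated orders. At $0$ the orders are $0,\ldots,2m-1$, so $V=Y\oplus F_0$.

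We estimate $|\Sigma|$ by the Cauchy-Schwarz inequality, a standard way to produce large multiplicities (compare \cite{ppy}). Let $U$ be the $GL_{2m}$-representation of the $m\times m$ square. It is self-dual for $SL_{2m}$. Write $U^{\otimes5}=\bigoplus_\mu U_\mu^{\oplus c_\mu}$, where $\mu$ runs over the partitions of $5m^2$ with at most $2m$ rows. These $U_\mu$ remain pairwise nonisomorphic for $SL_{2m}$. By Theorem \ref{mtv},
\[|\Sigma|=\dim\bigl(U^{\otimes10}\bigr)^{SL_{2m}}=\sum_\mu c_\mu^2.\]
The Cauchy identity gives
\[\sum_\mu(\dim U_\mu)^2=\dim\mathrm{Sym}^{5m^2}\bigl(\C^{2m}\otimes\C^{2m}\bigr)=\binom{9m^2-1}{5m^2}\le2^{9m^2}.\]
Hence $(\dim U)^{10}=\bigl(\sum_\mu c_\mu\dim U_\mu\bigr)^2\le2^{9m^2}|\Sigma|$. By the hook content formula,
\[\dim U=\prod_{a,b=1}^m\frac{m+a+b-1}{a+b-1}.\]
The involution $(a,b)\mapsto(m+1-a,m+1-b)$ replaces $h=a+b-1$ by $2m-h$, and
\[\frac{(m+h)(3m-h)}{h(2m-h)}=1+\frac{3m^2}{h(2m-h)}\ge4.\]
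So $\dim U\ge2^{m^2}$, and $|\Sigma|\ge2^{10m^2-9m^2}=2^{m^2}$.\qed
\end{proofs}

\end{document}
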